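\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Dv}{\nabla\cdot}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}

\title[Partial Regularity for Density-Dependent Flow]
{Partial Regularity and Its Failure for the Density-Dependent Incompressible Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The partial regularity problem for the three-dimensional density-dependent incompressible Navier--Stokes equations is studied for densities that are only bounded above and below. The validity of the Caffarelli--Kohn--Nirenberg theorem is shown to depend on the density ratio. When the ratio is below an absolute constant, suitable weak solutions exist for all finite-energy periodic data, and their singular set has one-dimensional parabolic measure zero. For every ratio larger than $24$ the theorem is false: a suitable weak solution of the unforced equations is constructed in a space-time cylinder, whose density takes two values and whose velocity is unbounded near every point.
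\end{abstract}

\maketitle

\section{Introduction}

A mixture of immiscible liquids is an incompressible fluid whose density varies from point to point. Each particle keeps its density, and no mechanism smooths it, so the density is in general only a bounded measurable function. With unit viscosity, the three-dimensional flow obeys the system (\cite{AKM,Lions})
\begin{subequations}\label{ins}
\begin{align}
&\partial_t\rho+\Dv(\rho u)=0,\label{mass}\\
&\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=f,\label{mom}\\
&\Dv u=0,
\end{align}
\end{subequations}
where $\rho>0$ is the density, $u$ the velocity, $P$ the pressure and $f$ an external force. We consider \eqref{ins} either in an open subset of space-time, or on the torus $\T^3$ with the initial condition
\begin{equation}\label{ic}
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{equation}
A point of space-time is \emph{singular} if $u$ is not essentially bounded in any neighborhood of it.

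For $\rho\equiv1$, the study of singular points began with Scheffer \cite{Sch}. Caffarelli, Kohn and Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution has one-dimensional parabolic Hausdorff measure zero. Other proofs were given by Lin \cite{Lin} and Ladyzhenskaya--Seregin \cite{LS}, and Seregin \cite{Se} treated the boundary. The theorem is local: it holds in any open set where $f=0$, whatever drives the flow elsewhere. The same is true of the interior regularity criterion of Serrin \cite{Serrin} and Struwe \cite{St}.

For variable density, global weak solutions of finite energy are available \cite{AKM,Lions}. Strong solutions with Sobolev densities were obtained in \cite{CK,D}, and Kim \cite{K} proved a continuation criterion of Serrin type. For merely bounded densities, well-posedness was established by Danchin--Mucha \cite{DM}, Huang--Paicu--Zhang \cite{HPZ} and Paicu--Zhang--Zhang \cite{PZZ}, and then for small critical velocities in \cite{Z,DW,HSWZ,HSWZZ}. See \cite{HNS} for velocities in $VMO^{-1}$ with $C^1$ densities. These results are global in space and do not describe the singular set of a weak solution. To our knowledge, it has remained open whether the Caffarelli--Kohn--Nirenberg theorem holds for \eqref{ins}. The obstacle is the pressure, which now solves an elliptic equation with the measurable coefficient $1/\rho$.

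In this paper we show that the theorem holds when the density ratio is close to one, and that it is false in general. We use the strategy of Li and Wang \cite{LW} for density-dependent liquid crystal flows, which builds on Danchin \cite{D}. The velocity is regarded as a solution of the linear problem
\begin{equation}\label{lin}
\begin{cases}
\partial_t\rho+b\cdot\nabla\rho=0,\\
\rho(\partial_tv+b\cdot\nabla v)-\Delta v+\nabla\pi=f,\\
\Dv v=0,
\end{cases}
\end{equation}
with a given solenoidal field $b$. It is estimated by maximal regularity, and limits are identified by weak-strong uniqueness. In \cite{D,LW} the constants depend on $\|\nabla\rho\|_{L^r}$. We need versions that depend only on the bounds of $\rho$. A localized version for small oscillation gives the positive result. A version in $L^s_tL^2_x$, valid for every ratio, controls the counterexample.

The counterexample rests on the following mechanism. A pressure pulse of duration $\ell^2$ that is bounded in $L^s_t$ can carry an impulse of size $\ell^{2-2/s}$. For constant density it produces a harmonic potential flow, as in the example of Serrin \cite{Serrin}, and this flow is smooth in space. For variable density it produces a flow $\rho^{-1}\nabla\psi$ with $\Dv(\rho^{-1}\nabla\psi)=0$. As in the elliptic examples of Meyers \cite{M} and Piccinini--Spagnolo \cite{PS}, $\nabla\psi$ may grow like $|x|^{\alpha-1}$ with $\alpha>0$ small. Viscosity stops this growth only at the scale $\ell$, where the velocity has reached $\ell^{1+\alpha-2/s}$. This is large when $s<2$ and $\alpha$ is small. We place such focusing regions densely in space-time, in a way that survives transport by the flow.

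Section 2 contains the statements. Section 3 collects the linear estimates. Partial regularity and the existence of suitable weak solutions are proved in Section 4. In Section 5 we construct a class of small global solutions and prove its stability. The counterexample is found in this class in Section 6.

\section{Main Results}

We write $\|\cdot\|_p$ for the $L^p$ norm in space and $L^p_tL^q_x$ for mixed Lebesgue spaces. For $z=(t,x)$ we set $Q_r(z)=(t-r^2,t+r^2)\times B_r(x)$, and $Q_r=Q_r(0)$. The one-dimensional parabolic Hausdorff measure is denoted by $\mathcal P^1$.

\begin{Definition}\label{def}
A triple $(\rho,u,P)$ is a \emph{suitable weak solution} of \eqref{ins} with $f=0$ in an open set $D$ if the following conditions hold on every cylinder compactly contained in $D$:
\begin{enumerate}
\item[(i)] $\rho$ lies between two positive constants, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, and $P\in L^{3/2}$;
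\item[(ii)] $\partial_tu,\nabla^2u,\nabla P\in L^{3/2}_tL^{9/8}_x$;
\item[(iii)] \eqref{mass} holds in distributions, the other two equations hold almost everywhere, and for all test functions $\phi\ge0$,
\begin{equation}\label{lei}
2\iint|\nabla u|^2\phi\le\iint\Big(\rho|u|^2(\partial_t\phi+u\cdot\nabla\phi)+|u|^2\Delta\phi+2Pu\cdot\nabla\phi\Big).
\end{equation}
\end{enumerate}
\end{Definition}

Condition (ii) is the regularity of Sohr--von Wahl \cite{SvW}, in the form used by Seregin \cite{Se}. For constant density it follows from the other conditions by the interior theory of the Stokes system, so we recover the usual definition. Under (i) and (ii), the components of $\phi u$ are admissible test functions in \eqref{mass}. Hence \eqref{mom} is equivalent to its conservative form.

Our first result extends \cite{CKN} to discontinuous densities of small oscillation.

\begin{Theorem}\label{T1}
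There are absolute constants $\delta_0,\eps_0>0$ with the following properties.
\begin{enumerate}
\item Let $(\rho,u,P)$ be a suitable weak solution in $D$ with $1\le\rho\le1+\delta_0$. If $z\in D$ and
\begin{equation}\label{crit}
\limsup_{r\to0}\frac1r\iint_{Q_r(z)}|\nabla u|^2<\eps_0,
\end{equation}
then $u$ is H\"older continuous near $z$. The singular set has $\mathcal P^1$ measure zero.
\item Let $1\le\rho_0\le1+\delta_0$, let $u_0\in L^2(\T^3)$ be solenoidal, and let $f=0$. Then \eqref{ins}--\eqref{ic} has a global weak solution of finite energy which is suitable in $(0,\infty)\times\T^3$ and satisfies $1\le\rho\le1+\delta_0$.
\end{enumerate}
\end{Theorem}

For a constant $m>0$, the triple $(\rho/m,\,mu,\,mP)(mt,x)$ is again a solution. Thus only the local ratio $\sup\rho/\inf\rho$ matters. In particular, the singular set of a suitable weak solution with continuous density is $\mathcal P^1$-null, whatever the global ratio.

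The restriction on the ratio cannot be removed. For $3/2\le s<2$ and functions on $(0,1)\times\T^3$, put
\[
\|(u,P)\|_{Y}:=\|u\|_{L^\infty_tL^2_x}+\|u\|_{L^4_tH^1_x}+\|(\partial_tu,\nabla^2u,\nabla P)\|_{L^s_tL^2_x},
\]
where $P$ is normalized to have zero mean in space.

\begin{Theorem}\label{T2}
Let $3/2\le s<2$, $\Lambda>8s/(2-s)$ and $\eps>0$, and let $U\subset\T^3$ be a ball of arbitrarily small radius. There is a solution $(\rho,u,P)$ of \eqref{ins} in $(0,1)\times\T^3$, with $u|_{t=0}=0$ and a force $f$ supported in $[0,1]\times\overline U$, such that:
\begin{enumerate}
\item $\rho$ takes only the values $1$ and $\Lambda$, and $\|(u,P)\|_Y+\|f\|_{L^s_tL^2_x}\le\eps$;
\item in $(0,1)\times(\T^3\setminus\overline U)$ it is a suitable weak solution of the unforced system, with equality in \eqref{lei};
\item every point of $(0,1)\times\T^3$ is singular.
\end{enumerate}
\end{Theorem}

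\begin{Remark}
The choice $s=3/2$ allows every $\Lambda>24$. For $\Lambda>40$ we may take $s=5/3$, so that $P\in L^{5/3}$ as for Leray solutions. Since $u\in L^4_tH^1_x$, the upper limit in \eqref{crit} is zero at every point, and $u$ belongs to the Serrin class $L^4_tL^6_x$. Moreover, $\iint(|u|^3+|P|^{3/2})$ is as small as we wish. So the local regularity criteria of \cite{CKN}, \cite{Lin} and \cite{Serrin,St} all fail for \eqref{ins}. The example also satisfies any weaker definition of suitability, for instance the one without (ii).
\end{Remark}

\begin{Remark}
We do not determine the critical ratio. Theorem \ref{T2} disproves the theorem of \cite{CKN} in its local form. It does not decide whether, for large ratios, singular points can arise in a Cauchy problem with no force anywhere.
\end{Remark}

\section{Maximal Regularity}

We first recall the estimate for constant density (see \cite{GS}).

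\begin{Theorem}\label{MR}
Let $\Omega=\R^3$ or $\T^3$, $1<p,q<\infty$ and $F\in L^p(0,T;L^q(\Omega))$. The problem
\[
\partial_tw-\Delta w+\nabla\pi=F,\qquad\Dv w=0,\qquad w|_{t=0}=0
\]
has a unique solution with $\|(\partial_tw,\nabla^2w,\nabla\pi)\|_{L^p_tL^q_x}\le C\|F\|_{L^p_tL^q_x}$, where $C$ does not depend on $T$.
\end{Theorem}

For a cylinder $Q$, set $X(Q)=L^{3/2}_tL^{9/8}_x(Q)$ and
\[
[v,q]_Q=\|\partial_tv\|_{X(Q)}+\|\nabla^2v\|_{X(Q)}+\|\nabla q\|_{X(Q)}.
\]

\begin{Lemma}\label{int}
Let $v$ be solenoidal in $Q_1$, with $[v,q]_{Q_1}<\infty$.
\begin{enumerate}
\item There is an affine field $l=l(x)$ with $\|v-l\|_{L^1(Q_1)}\le C[v,q]_{Q_1}$.
\item If $\partial_tv-\Delta v+\nabla q=0$ in $Q_1$, then $[v,q]_{Q_\theta}\le C\theta^{8/3}[v,q]_{Q_1}$ for $0<\theta\le1/2$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), compare $v$ with its time average, and apply the Poincar\'e inequality twice to this average.

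For (2), note that $q$ is harmonic in $x$. Hence $\|\nabla q(t)\|_{C^2(B_{7/8})}\le C\|\nabla q(t)\|_{L^{9/8}(B_1)}$. Take $\zeta\in C_c^\infty(B_{7/8})$ equal to one on $B_{3/4}$, and set
\[
y(t)=-\int_{-1}^te^{(t-t')\Delta}(\zeta\nabla q)(t')\,dt'.
\]
Then $|y|+|\nabla^2y|\le C[v,q]_{Q_1}$. The field $v-l-y$ solves the heat equation in $(-1,1)\times B_{3/4}$, so its second derivatives on $Q_{1/2}$ are bounded by its $L^1$ norm. Thus $\nabla^2v$, $\nabla q$ and $\partial_tv=\Delta v-\nabla q$ are bounded in $L^{3/2}_tL^\infty_x(Q_{1/2})$ by $C[v,q]_{Q_1}$. H\"older's inequality on $B_\theta$ gives the factor $\theta^{8/3}$.
\end{proof}

The next lemma is a maximal regularity estimate for \eqref{lin} with forces of short duration. It needs no smallness of the oscillation of $\rho$.

\begin{Lemma}\label{pulse}
Let $T\le1$. On $[0,T]\times\T^3$, let $b$ be bounded and solenoidal with $\|b\|_{L^4_tH^1_x}\le1$, and let $1\le\rho\le\Lambda$ be a Lipschitz solution of the first equation of \eqref{lin}. Suppose that $f\in L^2_tL^2_x$ vanishes outside a time interval of length $\tau\le1$. Then the solution of \eqref{lin} with $v|_{t=0}=0$ satisfies, on $(0,T)$,
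\[
\|(v,\pi)\|_Y\le C(\Lambda,s)\,\tau^{\frac1s-\frac12}\|f\|_{L^2_tL^2_x}.
\]
\end{Lemma}

\begin{proof}
A unique solution in $H^1_tL^2_x\cap L^2_tH^2_x$ exists by the Galerkin method. After a time shift we may assume that $f$ is supported in $[0,\tau]$. Put $A=\tau^{1/2}\|f\|_{L^2_tL^2_x}$, so that $\|f\|_{L^1_tL^2_x}\le A$. The energy identity gives
\[
\|v\|_{L^\infty_tL^2_x}+\|\nabla v\|_{L^2_tL^2_x}\le CA.
\]
Next multiply the equation by $\partial_tv$, and use
\[
\|\Delta v\|_2^2+\|\nabla\pi\|_2^2=\|\Delta v-\nabla\pi\|_2^2,\qquad
\|b\cdot\nabla v\|_2^2\le C\|b\|_{H^1}^2\|\nabla v\|_2\|\nabla^2v\|_2.
\]
With $Z=\|(\partial_tv,\nabla^2v,\nabla\pi)\|_2$, we obtain
\begin{equation}\label{H1}
\frac d{dt}\|\nabla v\|_2^2+cZ^2\le C\|f\|_2^2+C\|b\|_{H^1}^4\|\nabla v\|_2^2.
\end{equation}
Multiplication by $t+\tau$ and Gr\"onwall's inequality yield
\[
\sup_t\,(t+\tau)\|\nabla v\|_2^2+\int(t+\tau)Z^2\,dt\le CA^2.
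\]
Hence $\|v\|_{L^4_tH^1_x}\le CA\tau^{-1/4}\le CA\tau^{1/s-1}$. Finally, by H\"older's inequality,
\[
\int Z^s\,dt\le CA^s\Big(\int_0^\infty(t+\tau)^{-\frac s{2-s}}dt\Big)^{1-\frac s2}\le CA^s\tau^{1-s}.\qedhere
\]
\end{proof}

\section{Partial Regularity}

In this section we prove Theorem \ref{T1}. As in \cite{DM,HPZ}, the term $(1-\rho)\partial_tu$ is treated as a force. Here this is done in every small cylinder.

\subsection{Estimates between two scales}

Let $(\rho,u,P)$ be suitable, with $1\le\rho\le1+\delta$ and $\delta\le1$. For $Q_r(z)\Subset D$, $z=(t_0,x_0)$, define the scale-invariant quantities
\begin{align*}
E(r)&=\frac1r\iint_{Q_r(z)}|\nabla u|^2,&
G(r)^2&=E(r)+\operatorname*{ess\,sup}_{|t-t_0|<r^2}\frac1r\int_{B_r(x_0)}|u|^2,\\
L(r)&=\frac1{r^4}\iint_{Q_r(z)}|u|,&
H(r)&=\frac1r[u,P]_{Q_r(z)}.
\end{align*}

\begin{Lemma}\label{two}
For $0<\theta\le1/2$ and $\eta>0$, with the right-hand sides evaluated at $r$,
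\begin{align}
H(\theta r)&\le C(\theta^{5/3}+\delta\theta^{-1})H+C\theta^{-1}E^{1/2}G,\label{dH}\\
L(\theta r)&\le C\theta L+C\theta^{-4}H,\label{dL}\\
G(\theta r)&\le C\theta^{-1/2}\big((\eta+E^{1/2})G+C_\eta(L+H)\big).\label{dG}
\end{align}
\end{Lemma}

\begin{proof}
By scaling, let $r=1$ and $z=0$. Interpolation between $L^\infty_tL^2_x$ and $L^2_tL^6_x$ gives
\begin{equation}\label{nl}
\|u\cdot\nabla u\|_{X(Q_1)}\le\|u\|_{L^6_tL^{18/7}_x(Q_1)}\|\nabla u\|_{L^2(Q_1)}\le CGE^{1/2}.
\end{equation}
Let $(w,\pi)$ be given by Theorem \ref{MR} on $(-1,1)\times\R^3$ with
\[
F=\big((1-\rho)\partial_tu-\rho u\cdot\nabla u\big)\mathbf 1_{Q_1}.
\]
Then $[w,\pi]_{Q_1}\le C(\delta H+E^{1/2}G)$. Lemma \ref{int}(2) applies to $(u-w,P-\pi)$, and \eqref{dH} follows.

Let $l$ be the affine field of Lemma \ref{int}(1) for $u$. Then $\sup_{B_1}|l|\le C(L+H)$. Writing $u=l+(u-l)$ on $Q_\theta$, we obtain \eqref{dL}.

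For \eqref{dG}, fix $0\le\phi\in C_c^\infty(Q_1)$ with $\phi=1$ on $Q_{1/2}$, and put $m=\|u\|_{L^3(Q_1)}$. In \eqref{lei} we may subtract from $P$ its mean over $B_1$. The Sobolev inequality then bounds the pressure term by $CmH$. Hence
\begin{equation}\label{G1}
G(1/2)^2\le C(m^2+mH)+C\sup_{|t|<1}\Big|\int_{-1}^t\!\!\int\rho|u|^2u\cdot\nabla\phi\Big|.
\end{equation}
Let $\bar u(t)$ be the mean of $u$ over $B_1$. We have $\|\bar u'\|_{L^1}\le CH$ and $\|\bar u\|_{L^\infty}\le C(L+H)$. Testing \eqref{mass} with $|\bar u|^2\phi$ gives
\[
\Big|\int_{-1}^t\!\!\int\rho|\bar u|^2u\cdot\nabla\phi\Big|
\le C\|\bar u\|_{L^\infty}\big(\|\bar u\|_{L^\infty}+\|\bar u'\|_{L^1}\big)\le C(L+H)^2.
\]
The remaining part of the flux is bounded by
\[
C\int_{-1}^1\|u\|_{L^2(B_1)}\|u-\bar u\|_{L^6(B_1)}\|u+\bar u\|_{L^3(B_1)}\,dt\le CGE^{1/2}m.
\]
Inserting these bounds in \eqref{G1}, we find $G(1/2)\le C(m+L+H+E^{1/2}G)$. Since $\|u\|_{L^{10/3}(Q_1)}\le CG$, interpolation gives $m\le\eta G+C_\eta L$. Finally, $G(\theta)\le(2\theta)^{-1/2}G(1/2)$.
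\end{proof}

\subsection{Iteration and the singular set}

Choose first $\theta$, and then $\delta_0$ and $\eta$, so small that for $\delta\le\delta_0$ Lemma \ref{two} becomes
\begin{align}
H(\theta r)&\le\tfrac12\theta^{3/2}H+CE^{1/2}G,\label{H2}\\
L(\theta r)&\le\tfrac14\theta^{3/4}L+CH,\notag\\
G(\theta r)&\le(\tfrac14\theta^{3/4}+CE^{1/2})G+C(L+H).\notag
\end{align}
Set $\Psi=G+K_1L+K_2H$. Choosing $K_1$ large, then $K_2$ large, and then $\eps_0$ small, we obtain
\begin{equation}\label{Psi}
E(r)\le\eps_0\quad\Longrightarrow\quad\Psi(\theta r)\le\theta^{3/4}\Psi(r).
\end{equation}

Assume \eqref{crit}. By \eqref{Psi}, the quantity $\Psi$ centered at $z$ tends to zero along a geometric sequence of radii. For $z'\in Q_{r/2}(z)$ we have $\Psi(z',r/2)\le C\Psi(z,r)$. So there is $r_0>0$ such that $\Psi(z',r_0)\le\eps_0^{1/2}$ for all $z'$ near $z$.

Put $r_k=\theta^kr_0$. Since $E\le\Psi^2$, induction in \eqref{Psi} gives $G(z',r_k)\le Cr_k^{3/4}$. Then \eqref{H2} and $E^{1/2}\le G$ give $H(z',r_k)\le Cr_k^{3/2}$. By Lemma \ref{int}(1), there are affine fields $l_k$ with
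\[
r_k^{-5}\iint_{Q_{r_k}(z')}|u-l_k|\le Cr_k^{-1}H(z',r_k)\le Cr_k^{1/2}.
\]
It follows that $|\nabla l_{k+1}-\nabla l_k|\le Cr_k^{-1/2}$, and hence $|\nabla l_k|\le Cr_k^{-1/2}$. The mean oscillation of $u$ over $Q_{r_k}(z')$ is therefore at most $Cr_k^{1/2}$, uniformly in $z'$. By Campanato's criterion, $u$ is H\"older continuous near $z$.

The set where \eqref{crit} fails has $\mathcal P^1$ measure zero by the covering argument of \cite[Section 6]{CKN}, which uses only $\nabla u\in L^2_{\rm loc}$. This proves Theorem \ref{T1}(1).

\subsection{Existence of suitable weak solutions}

Mollify the data, and consider \eqref{lin} with $f=0$, $v=u_k$ and $b=b_k$, where $b_k$ is the spatial mollification of $u_k$ at scale $1/k$. This problem has a global smooth solution $(\rho_k,u_k,P_k)$ with $1\le\rho_k\le1+\delta_0$; see \cite[Section 2.4]{Lions}. The energy identity and the interpolation in \eqref{nl} bound $b_k\cdot\nabla u_k$ in $X((0,T)\times\T^3)$ for each $T$. Moreover,
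\[
\partial_t(tu_k)-\Delta(tu_k)+\nabla(tP_k)=(1-\rho_k)\partial_t(tu_k)+\rho_ku_k-t\rho_kb_k\cdot\nabla u_k.
\]
We apply Theorem \ref{MR}. After decreasing $\delta_0$, independently of $T$, the first term on the right is absorbed. Hence $\partial_tu_k$, $\nabla^2u_k$ and $\nabla P_k$ are bounded in $X((t_1,T)\times\T^3)$ for all $0<t_1<T$.

By the Aubin--Lions lemma and the energy bound, a subsequence of $u_k$ converges to some $u$ in $L^3((0,T)\times\T^3)$, and $b_k$ has the same limit. We may also assume that $\rho_k\rightharpoonup\rho$ weakly-$*$, and that the mean-zero pressures converge weakly in $L^{3/2}((t_1,T)\times\T^3)$. This suffices to pass to the limit in the conservative form of the equations, including the initial conditions.

The approximations satisfy \eqref{lei} as an equality, with $b_k\cdot\nabla\phi$ in place of $u\cdot\nabla\phi$ in the first term on the right. The right-hand side converges, and the left-hand side is lower semicontinuous. The global energy inequality follows in the same way. This completes the proof of Theorem \ref{T1}.

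\section{Global Existence and Weak-Strong Uniqueness}

From now on, $s$, $\Lambda$, $\eps$ and $U$ are as in Theorem \ref{T2}.

\subsection{Small global solutions}

For $f\in C_c^\infty((0,1)\times U)$, define
\[
\|f\|_*=\inf\sum_j|I_j|^{\frac1s-\frac12}\|f_j\|_{L^2_tL^2_x}.
\]
The infimum is over finite sums $f=\sum_jf_j$ with $f_j\in C_c^\infty(I_j\times U)$ and intervals $I_j\subset(0,1)$. By H\"older's inequality, $\|f\|_{L^s_tL^2_x}\le\|f\|_*$. We call $(\rho_0,f)$ \emph{admissible} if $\rho_0$ is Lipschitz, $1\le\rho_0\le\Lambda$, and $\|f\|_*<\eps_1$, where $\eps_1$ is fixed in the next proof.

\begin{Proposition}\label{glob}
For admissible $(\rho_0,f)$ and $u_0=0$, the problem \eqref{ins}--\eqref{ic} has a unique strong solution on $[0,1]$. It satisfies
\begin{gather}
\|(u,P)\|_Y+\|f\|_{L^s_tL^2_x}\le\min\{\eps,1/2\},\label{unif}\\
\|u\|_{L^\infty_tH^2_x}+\|\partial_tu\|_{L^2_tH^1_x}+\|\nabla u\|_{L^2_tL^\infty_x}\le C(\Lambda,f).\label{high}
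\end{gather}
The constant in \eqref{high} does not depend on the Lipschitz norm of $\rho_0$.
\end{Proposition}

\begin{proof}
By the classical theory \cite{AKM,CK,D,K}, there is a unique local solution with Lipschitz density and with the regularity in \eqref{high}. It can be continued as long as $\|u\|_{H^1}$ stays bounded.

Consider an interval $[0,T]$ on which $\|u\|_{L^4_tH^1_x}\le1$. We use a linear decomposition of the kind introduced in \cite{Z}. By linear uniqueness, $u=\sum_jv_j$, where $v_j$ solves \eqref{lin} with $b=u$ and force $f_j$. Lemma \ref{pulse} gives $\|(u,P)\|_Y\le C\|f\|_*$ on $[0,T]$. For $\eps_1$ small this yields \eqref{unif}, which improves the assumed bound. By continuity, \eqref{unif} holds on the whole interval of existence. Now \eqref{H1}, with $v=b=u$, bounds $u$ in $L^\infty_tH^1_x\cap L^2_tH^2_x\cap H^1_tL^2_x$ by $C(\Lambda,f)$. Hence the solution exists on $[0,1]$.

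Differentiate \eqref{mom} in time, multiply by $u_t$, and use $\rho_t=-\Dv(\rho u)$. The $H^1$ bound and the Sobolev inequality give
\begin{align*}
\frac d{dt}\int\rho|u_t|^2+2\|\nabla u_t\|_2^2
&\le C\int\Big(|f_t||u_t|+|\nabla u||u_t|^2+|u|\,\big|\nabla|u_t|^2\big|\\
&\qquad\qquad+|u|\,\big|\nabla\big((u\cdot\nabla u)\cdot u_t\big)\big|\Big)\\
&\le\|\nabla u_t\|_2^2+C\big(\|u_t\|_2^2+\|u\|_{H^2}^2+\|f_t\|_2^2\big).
\end{align*}
As $u$ vanishes near $t=0$, this bounds $u_t$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$. The stationary Stokes estimates in $L^2$ and $L^6$ then bound $u$ in $L^\infty_tH^2_x\cap L^2_tW^{2,6}_x$, which proves \eqref{high}.
\end{proof}

\subsection{Limits of strong solutions}

Let $\cS_0$ be the set of triples $(\rho,u,f)$ given by Proposition \ref{glob}. Let $\cS$ be its closure in
\[
C([0,1];H^{-1}(\T^3))\times L^2((0,1)\times\T^3)\times L^s_tL^2_x.
\]
Thus $\cS$ is a complete metric space.

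\begin{Lemma}\label{stab}
\begin{enumerate}
\item Every element of $\cS$ solves \eqref{ins} for some $P$, with $u|_{t=0}=0$ and $1\le\rho\le\Lambda$. It satisfies \eqref{unif} and statement (2) of Theorem \ref{T2}.
\item Let $(\rho_0^n,f^n)$ and $(\rho_0,f)$ be admissible. If $\rho_0^n\rightharpoonup\rho_0$ weakly-$*$ and $f^n\to f$ in $L^s_tL^2_x$, then the corresponding solutions converge in $\cS$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take a sequence in $\cS_0$ whose forces converge in $L^s_tL^2_x$. By \eqref{unif} and the Aubin--Lions lemma, a subsequence of the velocities converges in $L^s_tH^1_x$. By interpolation with \eqref{unif}, it also converges in $L^2_tH^1_x$, in $L^3$, and in $L^p_tL^2_x$ for all $p<\infty$. The time derivatives of the densities are bounded in $L^\infty_tH^{-1}_x$. So, along a further subsequence, the densities converge in $C([0,1];H^{-1})$ and weakly-$*$, and the pressures converge weakly in $L^s_tH^1_x$. Every term in the conservative equations and in the local energy equality passes to the limit. This proves (1).

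For (2), let $(\rho',u')$ be a subsequential limit, and let $(\rho,u)$ be the strong solution with data $(\rho_0,f)$. We argue as in \cite[Section 6]{LW}. The differences $w=u'-u$ and $\vartheta=\rho'-\rho$ vanish at $t=0$ and satisfy
\begin{gather*}
\rho'(\partial_tw+u'\cdot\nabla w)-\Delta w+\nabla\pi=-\vartheta(\partial_tu+u\cdot\nabla u)-\rho'w\cdot\nabla u,\\
\partial_t\vartheta+u'\cdot\nabla\vartheta=-w\cdot\nabla\rho.
\end{gather*}
Bounded solutions of transport equations with a solenoidal $L^1_tH^1_x$ field are renormalized \cite{DL}. Hence $\|\vartheta(t)\|_2\le C\int_0^t\|w\|_2$. The regularity in \eqref{unif} allows us to multiply the first equation by $w$, which gives
\[
\frac12\frac d{dt}\int\rho'|w|^2+\|\nabla w\|_2^2\le\|\vartheta\|_2\|\partial_tu+u\cdot\nabla u\|_3\|w\|_6+\Lambda\|\nabla u\|_\infty\|w\|_2^2.
\]
By \eqref{high} and Gr\"onwall's inequality, $w=0$ and $\vartheta=0$. So the whole sequence converges to $(\rho,u,f)$.
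\end{proof}

\section{Everywhere Singular Solutions}

The main step in the proof of Theorem \ref{T2} is the following.

\begin{Proposition}\label{dense}
For every nonempty open $O\subset(0,1)\times\T^3$ and every $N>0$, the elements of $\cS_0$ with $\|u\|_{L^\infty(O)}>N$ are dense in $\cS$.
\end{Proposition}

Fix admissible data $(\rho_0,f)$ and a point $(t_0,x_0)\in O$. We use coordinates in which $x_0=0$. Take $R>0$ so small that $[t_0,t_0+R]\times\overline B_{2R}\subset O$ and that $U$ contains a ball $U'$ disjoint from $B_{2R}$. Take $\kappa>0$ with $\|f\|_*+\kappa<\eps_1$. Let $0<\ell<R/4$ be a further parameter, which will tend to zero.

In the next three subsections, constants may depend on $\rho_0,f,R,U',N,\Lambda$, but not on $\ell$, unless we say otherwise. We fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline B_{1/2}$, and write $\chi_r(x)=\chi(x/r)$.

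\subsection{A focusing density}

Choose a smooth even function $\sigma:\mathbb S^2\to[1/\Lambda,1]$ with
\[
\sigma(\omega)=1/\Lambda\quad\text{for }|\omega_3|\le1/2,\qquad\sigma(\omega)=1\quad\text{for }|\omega_3|\ge3/4.
\]
Let $\Phi$ minimize $\int\sigma|\nabla\Phi|^2/\int\sigma\Phi^2$ among odd functions on $\mathbb S^2$. Write the minimum as $\alpha(\alpha+1)$ with $\alpha>0$. The trial function $\max\{-1,\min\{1,2\omega_3\}\}$ shows that the minimum is at most $8/\Lambda$. Hence
\begin{equation}\label{alpha}
0<\alpha\le\frac8\Lambda<\frac2s-1\le\frac13.
\end{equation}
The function $\Phi$ is smooth and solves $-\operatorname{div}_{\mathbb S^2}(\sigma\nabla\Phi)=\alpha(\alpha+1)\sigma\Phi$. Extend $\sigma$ to be homogeneous of degree zero. Then
\[
\psi_0(x)=|x|^{-1-\alpha}\Phi(x/|x|)\quad\text{solves}\quad\Dv(\sigma\nabla\psi_0)=0\quad\text{in }\R^3\setminus\{0\}.
\]
The density we wish to insert is $\rho_\ell=\chi_\ell+(1-\chi_\ell)/\sigma$. It is smooth, takes values in $[1,\Lambda]$, equals $1/\sigma$ outside $B_\ell$, and satisfies $|\nabla\rho_\ell|\le C/(|x|+\ell)$.

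The flow before time $t_0$ deforms any inserted structure, and is itself changed by the insertion. We deal with this by a fixed point.

\begin{Lemma}\label{fix}
There is a Lipschitz $\rho_0^\ell$, with values in $[1,\Lambda]$ and $\|\rho_0^\ell-\rho_0\|_1\le\Lambda|B_{2R}|$, such that the solution with data $(\rho_0^\ell,f)$ satisfies
\begin{equation}\label{rt0}
\rho(t_0)=\rho_\ell\ \text{ in }B_R,\qquad|\nabla\rho(t_0)|\le C\ \text{ outside }B_{R/4}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\mathcal K$ be the set of functions with values in $[1,\Lambda]$ and Lipschitz constant at most $K$. It is convex and compact in $C(\T^3)$. For $\varrho\in\mathcal K$, let $\Xi_\varrho$ be the flow map from time $0$ to time $t_0$ of the solution with data $(\varrho,f)$. It preserves measure. By \eqref{high}, it is bi-Lipschitz with a constant independent of $\varrho$ and $K$. Define
\[
\mathcal T\varrho=(\chi_{2R}\rho_\ell)\circ\Xi_\varrho+(1-\chi_{2R}\circ\Xi_\varrho)\rho_0.
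\]
Then $\mathcal T$ maps $\mathcal K$ into itself if $K=K(\ell)$ is large enough.

If $\varrho_n\to\varrho$ in $\mathcal K$, then Lemma \ref{stab}(2) and \eqref{high} show that the velocities converge in $L^1_tL^\infty_x$. So the flow maps converge uniformly, and $\mathcal T$ is continuous. By Schauder's theorem, it has a fixed point $\rho_0^\ell$. This function equals $\rho_0$ outside a set of measure $|B_{2R}|$. The corresponding solution satisfies
\[
\rho(t_0)=\chi_{2R}\rho_\ell+(1-\chi_{2R})\,\rho_0\circ\Xi_{\rho_0^\ell}^{-1},
\]
and \eqref{rt0} follows.
\end{proof}

\subsection{A singular test field}

Let $a=\sigma$ in $B_R$ and $a=1/\rho(t_0)$ elsewhere, with $\rho(t_0)$ as in Lemma \ref{fix}. Then $a=1/\rho(t_0)$ outside $B_\ell$, and $a$ is Lipschitz outside $B_{R/4}$, uniformly in $\ell$.

The function $h=\Dv(\sigma\nabla(\chi_R\psi_0))$, computed for $x\ne0$, is smooth, odd and supported in an annulus. In particular it has zero mean. Let $\psi_1\in H^1(\T^3)$ be the mean-zero solution of $\Dv(a\nabla\psi_1)=-h$, so that $\|\psi_1\|_{H^1}\le C$. Put
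\[
\psi=\chi_R\psi_0+\psi_1,\qquad J=a\nabla\psi.
\]
Then $\Dv J=0$ in $\T^3\setminus\{0\}$.

On the support of $\chi_R$, rescaled interior estimates give $|\nabla^k\psi_1|\le C_k|x|^{-1/2-k}$. Away from the origin we use the $H^2$ and $C^1$ estimates for Lipschitz coefficients. Thus
\begin{equation}\label{Jb}
|\nabla^k\psi|\le C_k|x|^{-1-\alpha-k}\ \text{ on }\operatorname{supp}\chi_R,\qquad
\|J\|_{(H^1\cap L^\infty)(\T^3\setminus B_{R/2})}\le C.
\end{equation}

We claim that
\begin{equation}\label{Jlow}
\|J\|_{L^2(U')}\ge c>0\quad\text{for all }\ell.
\end{equation}
If not, take a sequence along which this norm tends to zero. By the Arzel\`a--Ascoli theorem we may assume that the coefficients $a$ converge uniformly, and then the functions $\psi_1$ converge in $H^1$. The limit $\psi$ solves an elliptic equation with a locally Lipschitz coefficient in the connected set $\T^3\setminus\{0\}$, and it is constant on $U'$. By unique continuation \cite{GL}, it is constant. This is impossible, because $\psi_1\in H^1$ while $\chi_R\psi_0\notin H^1$.

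The flux of $J$ through small spheres centered at $0$ vanishes, by the divergence theorem in their exterior. So we can correct the divergence of $(1-\chi_{2\ell})J$ by Bogovski\u\i's operator \cite[Chapter III]{Ga} on the annulus $\{\ell<|x|<2\ell\}$. We obtain a solenoidal $\varphi\in H^1(\T^3)$ with $\varphi=0$ in $B_\ell$ and $\varphi=J$ outside $B_{2\ell}$. By \eqref{Jb} and scaling,
\begin{equation}\label{phi}
|\nabla^k\varphi|\le C(|x|+\ell)^{-2-\alpha-k}\quad\text{on }\operatorname{supp}\chi_R,\qquad k=0,1,2.
\end{equation}
The essential property of $\varphi$ is that $\rho(t_0)\varphi$ is a gradient outside $B_{2\ell}$. More precisely,
\begin{equation}\label{Gam}
\rho(t_0)\varphi=\nabla\big((1-\chi_{2\ell})\psi\big)+\Gamma,\qquad
\operatorname{supp}\Gamma\subset\overline B_{2\ell},\qquad\|\Gamma\|_1\le C\ell^{1-\alpha}.
\end{equation}

\subsection{The effect of a short pulse}

By \eqref{Jlow}, there is $F\in C_c^\infty(U')$ with $\|F\|_2=1$ and $\int F\cdot\varphi\ge c/2$. Fix $0\le\beta\in C_c^\infty(0,1)$ with $\|\beta\|_{L^2}=1$. Set $t_1=t_0+\ell^2$ and
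\[
g(t,x)=\kappa\,\ell^{-2/s}\beta\Big(\frac{t-t_0}{\ell^2}\Big)F(x).
\]
Then $\|g\|_*\le\kappa$, so $(\rho_0^\ell,f+g)$ is admissible. Let $(\rho,u)$ be the corresponding solution. Up to time $t_0$ it coincides with the solution in Lemma \ref{fix}.

\begin{Lemma}\label{big}
If $\ell$ is small enough, then $\|u\|_{L^\infty(O)}>N$.
\end{Lemma}

\begin{proof}
Suppose instead that $|u|\le N$ on $[t_0,t_1]\times\overline B_{2R}$, where $N\ell\le1/2$. Test the conservative form of \eqref{mom} with $\varphi$ over $(t_0,t_1)$. Since $u$ is solenoidal, \eqref{Gam} gives
\begin{equation}\label{id}
\begin{split}
\int_{t_0}^{t_1}\!\!\int g\cdot\varphi
={}&\int\big(u(t_1)-u(t_0)\big)\cdot\Gamma+\int\big(\rho(t_1)-\rho(t_0)\big)u(t_1)\cdot\varphi\\
&+\int_{t_0}^{t_1}\!\!\int\big(\nabla u:\nabla\varphi-\rho u\otimes u:\nabla\varphi-f\cdot\varphi\big).
\end{split}
\end{equation}
The left-hand side is at least $c\kappa\ell^{2-2/s}$. We show that each term on the right is at most $C\ell^{1-\alpha}$.

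For the first term this follows from \eqref{Gam}. The term containing $f$ is at most $C\ell^2$, since $\|\varphi\|_1\le C$.

For the viscous term, write $\varphi=\chi_R\varphi+(1-\chi_R)\varphi$ and integrate by parts in the first piece. By \eqref{phi}, \eqref{Jb} and \eqref{unif}, it is bounded by
\[
N\ell^2\|\Delta(\chi_R\varphi)\|_1+C\int_{t_0}^{t_1}\|\nabla u\|_2\,dt\le C\ell^{1-\alpha}+C\ell^{3/2}.
\]
The convective term is bounded by
\[
CN^2\ell^2\int_{B_{R/2}}(|x|+\ell)^{-3-\alpha}dx+C\int_{t_0}^{t_1}\|u\|_4^2\,dt\le C\ell^{2-\alpha}+C\ell.
\]

It remains to estimate the change of density. Let $\gamma$ be the particle path with $\gamma(t_1)=x$, so that $\rho(t_1,x)=\rho(t_0,\gamma(t_0))$. If $x\in B_R$, the path has length at most $N\ell^2\le\ell/2$. By \eqref{rt0} and the bound on $\nabla\rho_\ell$,
\[
|\rho(t_1,x)-\rho(t_0,x)|\le\frac{C\ell^2}{|x|+\ell}.
\]
So $B_R$ contributes at most $C\ell^{2-\alpha}$. If $x\notin B_R$, the path stays outside $B_{R/2}$, and
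\[
|\rho(t_1,x)-\rho(t_0,x)|\le C\int_{t_0}^{t_1}|u(t,\gamma(t))|\,dt.
\]
The flow preserves measure, so the $L^2$ norm of this function of $x$ is at most $C\ell^2$. As $\varphi$ is bounded outside $B_R$ and $\|u(t_1)\|_2\le1$, this region contributes at most $C\ell^2$.

Thus \eqref{id} gives $c\kappa\ell^{2-2/s}\le C\ell^{1-\alpha}$. By \eqref{alpha}, $2-2/s<1-\alpha$. This is a contradiction for small $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dense}]
Take $R_n\to0$ and $\kappa_n\to0$, and for each $n$ choose $\ell_n$ by Lemma \ref{big}. The modified initial densities converge to $\rho_0$ in $L^1$, and the modified forces converge to $f$ in $L^s_tL^2_x$. By Lemma \ref{stab}(2), the modified solutions converge in $\cS$ to the solution with data $(\rho_0,f)$. Since $\cS_0$ is dense in $\cS$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

We conclude by a Baire category argument, in the manner familiar from differential inclusions \cite{DS}. Let $(O_k)$ be a countable base of nonempty open subsets of $(0,1)\times\T^3$, and put
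\begin{align*}
\mathcal U_k&=\big\{(\rho,u,f)\in\cS:\ \|u\|_{L^\infty(O_k)}>k\big\},\\
\mathcal V_k&=\Big\{(\rho,u,f)\in\cS:\ \int(\rho(0)-1)(\Lambda-\rho(0))\,dx<\frac1k\Big\}.
\end{align*}

The $L^\infty$ norm is lower semicontinuous under $L^2$ convergence, so $\mathcal U_k$ is open. It is dense by Proposition \ref{dense}.

The functional in the definition of $\mathcal V_k$ is concave, and hence upper semicontinuous under weak convergence. So $\mathcal V_k$ is open. Any Lipschitz function with values in $[1,\Lambda]$ is a weak-$*$ limit of functions with values in $\{1,\Lambda\}$. After mollification, it is a weak-$*$ limit of Lipschitz functions on which the functional tends to zero. By Lemma \ref{stab}(2), $\mathcal V_k$ is dense.

By Baire's theorem, there is an element $(\rho,u,f)$ of $\bigcap_k(\mathcal U_k\cap\mathcal V_k)$. Its initial density takes only the values $1$ and $\Lambda$. By renormalization \cite{DL}, the same is true at all times. Lemma \ref{stab}(1) gives the rest of statement (1), and statement (2). Every nonempty open set contains $O_k$ for infinitely many $k$, so $u$ is essentially unbounded on it. This is statement (3), and Theorem \ref{T2} is proved.

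\end{document}
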